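# Exponential small-scale creation for compactly supported vorticity in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth compactly supported solutions of the Euler equation on $\mathbb R^2$ whose vorticity Hessian grows exponentially for all time. We also construct compactly supported $C^{1,\alpha}$ solutions whose vorticity gradient grows exponentially for all time. On the half-plane we obtain double exponential growth of the gradient with no symmetry assumption. All three results come from a new maximum principle, which shows that the front stagnation point of a perturbed Sadovskii dipole remains hyperbolic at every small scale and for all time.

## 1. Introduction

We study the Euler equation
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\frac{z^\perp}{2\pi|z|^2}*\omega,\qquad z=(x,y)\in\mathbb R^2 .$$
Solutions that are odd in $y$ are the same as solutions on the half-plane $\mathbb H=\{y>0\}$. We use the classical well-posedness theory [MB]. In particular, compactly supported Lipschitz data on $\overline{\mathbb H}$ give global Lipschitz solutions with $C^1$ velocity, which conserve energy and impulse.

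### Previous results

Derivatives of the vorticity grow at most double exponentially. The known lower bounds are as follows.

* **The plane, compact support.** Choi and Jeong [CJ] obtained linear growth of $\|\nabla\omega\|_\infty$ near the Lamb dipole. Jeong, Yao and Zhou [JYZ] improved this to superlinear growth, in the sense that $\int_0^\infty\|\nabla\omega\|_\infty^{-1}dt<\infty$.
* **The plane, unbounded support.** Chen and Zhang [CZ] place infinitely many finite-time mechanisms far apart. With smooth finite-energy data they obtain subexponential lower bounds for the gradient, such as $\exp(t/\log_*t)$. They also obtain double exponential growth for a solution with non-integrable vorticity and unbounded velocity.
* **The torus.** Zlatoš [Z1] proved exponential growth of the gradient for $C^{1,\alpha}$ data and of the Hessian for smooth data. Lei and Shi [LS] proved a related result for $C^1$ data. They singled out exponential gradient growth for all time in the whole plane as an open problem.
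* **Domains with boundary.** Double exponential growth was proved by Kiselev and Šverák [KS] in the disc, by Xu [X] in symmetric domains, and by Zlatoš [Z2] in the half-plane. All three require the vorticity to be odd about a line normal to the boundary.

The results on the torus and in domains with boundary use a hyperbolic point held in place by two perpendicular lines, each a wall or an axis of symmetry. In the plane, compactly supported vorticity can drift away from such a point. A dipole carries its hyperbolic points with it, but it has only one axis of symmetry. Orbital stability does not control $\nabla u$, so it does not prevent small-scale debris from cancelling the strain. We show that this cancellation never happens at the front of a suitable dipole.

### New results

**Theorem 1.** Let $A>0$. In each case below there is a compactly supported $\omega_0$ on $\mathbb R^2$, with $|\omega_0|\le1$ and finite energy, whose solution satisfies the stated bounds for all $t\ge0$, with positive constants $c,c_\beta$.

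**(a)** $\omega_0\in C_c^\infty(\mathbb R^2)$, and
$$\|\nabla^2\omega(t)\|_\infty\ge ce^{At}.$$
The same solution satisfies $\sup_{s\le t}\|\omega(s)\|_{C^{1,\beta}}\ge c_\beta e^{\beta At}$ for every $\beta\in(0,1)$.

**(b)** For any given $\alpha\in(0,\frac12)$: $\omega_0\in C_c^{1,\alpha}(\mathbb R^2)$ is smooth except at one point, and
$$\|\nabla\omega(t)\|_\infty\ge ce^{At}.$$

**(c)** For any given $\alpha\in[\frac12,1)$: $\omega_0$ is as in (b), and $\sup_{s\le t}\|\nabla\omega(s)\|_\infty\ge ce^{At}$.

To my knowledge these are the first exponential lower bounds, in any norm, for compactly supported vorticity in the plane. Part (a) covers every Hölder norm above the Lipschitz norm. The endpoint, exponential growth of $\|\nabla\omega\|_\infty$ itself for $C^\infty$ data, is not proved here. As far as I know it is also open on the torus.

Theorem 1 follows from a structural result. Write $\|\omega\|=\int_{\mathbb H}y|\omega|$. Let $Q$ be a Sadovskii patch, that is, a maximizer of the energy among all $0\le\omega\le1$ on $\mathbb H$ with $\|\omega\|=1$. It is a travelling vortex patch attached to the axis (Section 5). Translate it so that its front point on the axis is the origin.

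**Theorem 2.** There is an absolute constant $\Lambda_0$ such that for every $\Lambda\ge\Lambda_0$ there are $r_0\in(0,1]$ and $\delta>0$ with the following property. Call a compactly supported Lipschitz function $\omega_0$ on $\overline{\mathbb H}$ *admissible* if
$$0\le\omega_0\le1,\qquad \|\omega_0-Q\|\le\delta,\qquad \omega_0\le y\ \text{ for }x\ge0,\qquad \omega_0=0\ \text{ for }x\ge r_0/50 .$$
For admissible data let $p(t)$ be the trajectory starting at the origin. Then for all $t\ge0$ and $0<|z|\le r_0$,
$$u(t,p(t)+z)-u(t,p(t))=\Sigma(t,|z|)\,(-x,y)+O(|z|),\qquad \Sigma(t,|z|)\ge\Lambda ,$$
where the constant in $O(|z|)$ is absolute.

If the vorticity is allowed to be nonzero on the boundary, the same structure gives the fastest possible type of growth.

**Theorem 3.** There is an absolute constant $R_0$ with the following property. Let $\omega_0$ be admissible, and suppose that $\omega_0\ge\frac12$ on
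$$T(a_0,b_0)=\{-b_0<x<-a_0,\ 0<y<|x|\},\qquad\text{where } 0<R_0a_0\le b_0\le r_0/2 .$$
Then $\|\nabla\omega(t)\|_{L^\infty(\mathbb H)}\ge\exp(e^{t/13})$ for all $t\ge0$.

No symmetry is assumed on $\mathbb H$. Among smooth functions $0\le\omega_0\le1$ supported in a fixed large rectangle $[-R,0]\times[0,R]$, these hypotheses hold on a nonempty set that is relatively open in the uniform norm.

### Method

In [KS] every scale contributes to the strain with the same sign, because positive vorticity cannot cross the vertical axis of symmetry. Here it can cross the vertical line through $p(t)$, and negative contributions could add up over an unbounded number of scales.

We observe that the self-interaction of vorticity concentrated near this line does not change the strain to leading order; see (3.2). The remainder is absorbed by a correction term that the hyperbolic flow damps faster than the strain itself. This gives a maximum principle in the scale variable (Proposition 7).

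The idea of deriving growth from the stability of a dipole comes from [CJ]. The decomposition (2.2) is a version without symmetry of the key lemma of [KS]. Passing from hyperbolicity to growth through the Hessian or through $C^{1,\alpha}$ data is an idea of [Z1].

In Sections 2–4, $C$ denotes absolute constants.

## 2. The velocity near a point of the axis

Identify $z=x+iy=|z|e^{i\theta}$ and $\zeta=\xi+i\eta=|\zeta|e^{i\theta'}$. Integrals are over $\mathbb H$. The Biot–Savart law reads
$$(u_1-iu_2)(z)=\frac1\pi\int\frac{\eta\,\omega(\zeta)}{(z-\zeta)(z-\bar\zeta)}\,d\zeta. \tag{2.1}$$
Put
$$k(z)=-\frac{xy}{|z|^4},\qquad \Sigma(r)=\frac2\pi\int_{|\zeta|>r}k\,\omega .$$
Then
$$V(z):=u(z)-u(0)=\Sigma(|z|)(-x,y)+E(z),\qquad E(z)=E[\omega](z)=\int e(z,\zeta)\,\omega(\zeta)\,d\zeta, \tag{2.2}$$
where
$$(e_1-ie_2)(z,\zeta)=\frac\eta\pi\left[\frac1{(z-\zeta)(z-\bar\zeta)}-\frac1{|\zeta|^2}\right]+\frac2\pi\mathbf 1_{|\zeta|>|z|}\,k(\zeta)\,z .$$

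For $|\zeta|\ge2|z|$ this is a second-order Taylor remainder in $z$, so $|e|\le C|z|^2|\zeta|^{-3}$. Otherwise $|e|\le C(|\zeta|^{-1}+|z-\zeta|^{-1})$. Hence, for $|\omega|\le1$ and $r\le|z|\le R$,
$$|E(z)|\le C|z|,\qquad |E[\omega\mathbf 1_{|\zeta|<r}](z)|\le Cr,\qquad |E[\omega\mathbf 1_{|\zeta|>R}](z)|\le C|z|^2/R. \tag{2.3}$$
We also have $|\Sigma(r)-\Sigma(R)|\le\log(R/r)$.

Define the forward sector $S=\{z\in\mathbb H:\ \cos\theta>1/20\}$.

**Lemma 4.** If $0\le\omega\le1$, and $\omega\le2y$ on $S$, then $|E_2(z)|\le Cy$ for $z\in S$ with $|z|\le1$.

*Proof.* By (2.3) we may assume $y\le x/4$. We have
$$e_2(z,\zeta)=\frac{2y}\pi\left[\frac{\eta(x-\xi)}{|z-\zeta|^2|z-\bar\zeta|^2}-\mathbf 1_{|\zeta|>|z|}k(\zeta)\right].$$
For $|\zeta|\ge2|z|$ the bracket is $O(|z||\zeta|^{-3})$. For $|\zeta|\le2|z|$ outside the half-disc $B=\{|\zeta-x|<x/2\}$, it is $O(|z|^{-2})$. On $B\subset S$ we have $\omega\le2\eta$, so the bracket times $\omega$ is $O(|z-\zeta|^{-1}+|z|^{-2})$. Each of these bounds has integral at most $C$ over its region. ∎

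## 3. A bilinear cancellation

Define
$$h(z)=\frac{x^2y}{|z|^5},\qquad f=k-\frac h2,\qquad L=-x\partial_x+y\partial_y .$$
Since $L\log|z|=1-2\cos^2\theta$, we have $(L+4)k=-8h\cos\theta$ and $(L+4)h=(10\cos^2\theta-2)h$. Therefore
$$(L+4)f=(1-8\cos\theta-5\cos^2\theta)\,h\ \ge\ \tfrac12h-C|z|^{-2}\mathbf 1_S. \tag{3.1}$$

**Proposition 5.** If $0\le\omega\le1$ has compact support in $\overline{\mathbb H}\setminus\{0\}$, then
$$\left|\int\omega\,\nabla f\cdot E[\omega]\right|\le C\int h\,\omega .$$

For a vertical filament of width $w$ at unit distance from the origin, the right side is of order $w^3$. A direct estimate of the left side gives only about $w^2$. To recover the missing power we need the following lemma.

**Lemma 6.** If $|g_1|,|g_2|\le\omega\le1$ and $\omega$ has compact support, then
$$\left|\iint\frac{(x-\xi)(y-\eta)}{|z-\zeta|^2}g_1(z)g_2(\zeta)\right|+\iint\frac{(x-\xi)^2}{|z-\zeta|^2}\omega(z)\omega(\zeta)\le C\int x^2\omega .$$

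*Proof.* By symmetry it suffices to integrate over $|\xi|\le|x|$. In the second integral, use $\omega(\zeta)\le1$. Integration in $\eta$ gives at most $\pi|x-\xi|$, and integration in $\xi$ then gives at most $Cx^2$.

For the first integral put $a(x)=\int\omega(x,y)\,dy$. By M. Riesz's theorem, convolution with $y/(d^2+y^2)$ is bounded on $L^4(\mathbb R)$, uniformly in $d\neq0$. For fixed $x$ and $\xi$, the integral in $(y,\eta)$ is therefore at most
$$C|x|\,a(x)^{3/4}a(\xi)^{1/4}\le C|x|\left(a(x)\,|\xi/x|^{-3/4}+a(\xi)\,|\xi/x|^{9/4}\right).$$
Integrating over $|\xi|\le|x|$ gives $C\int x^2a(x)\,dx$. ∎

*Proof of Proposition 5.* We symmetrize, as in the Delort–Schochet weak formulation. The integral equals $\frac12\iint\mathcal K(z,\zeta)\,\omega(z)\omega(\zeta)$, where
$$\mathcal K(z,\zeta)=\nabla f(z)\cdot e(z,\zeta)+\nabla f(\zeta)\cdot e(\zeta,z).$$
This kernel is homogeneous of degree $-4$. Extended by the same formula to the lower half-plane, it is odd under each of $z\mapsto\bar z$ and $\zeta\mapsto\bar\zeta$.

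On the vertical axis $\nabla f(iy)=(-y^{-3},0)$, so
$$\nabla f(iy)\cdot e(iy,i\eta)=-\frac1{\pi y\eta(\eta^2-y^2)} .$$
This expression is antisymmetric in $y$ and $\eta$. Hence
$$\mathcal K(iy,i\eta)=0\qquad(y\ne\eta). \tag{3.2}$$

Let $A_j=\{2^j\le|z|<2^{j+1}\}\cap\mathbb H$, and put
$$H_j=\int_{A_j}h\omega=\int_{A_j}\frac{\sin\theta\cos^2\theta}{|z|^2}\,\omega .$$
Splitting at $|\cos\theta|=H_j^{1/3}$ and using $\omega\le1$ gives
$$\int_{A_j}\frac{\sin\theta}{|z|^2}\,\omega\le CH_j^{1/3},\qquad\int_{A_j}\frac{\sin\theta\,|\cos\theta|}{|z|^2}\,\omega\le CH_j^{2/3}. \tag{3.3}$$
It suffices to prove that
$$\left|\iint_{A_i\times A_j}\mathcal K\,\omega\,\omega\right|\le C2^{-|i-j|}(H_i+H_j). \tag{3.4}$$

*Separated scales: $j\le i-2$.* Take $|z|=1$ and $|\zeta|=\lambda\le\frac12$. Then $e(z,\zeta)=O(\lambda^{-1})$, $e(\zeta,z)=O(\lambda^2)$ and $\nabla f(\zeta)=O(\lambda^{-3})$. The same bounds hold for all derivatives in $\theta$ and $\theta'$.

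Thus $\lambda\mathcal K$ is smooth in the angles, uniformly in $\lambda$. By oddness it is divisible by $\sin\theta\sin\theta'$. By (3.2) the quotient vanishes at $\theta=\theta'=\pi/2$. Homogeneity now gives
$$|\mathcal K|\le C\,\frac{|\zeta|}{|z|}\cdot\frac{\sin\theta\sin\theta'\,(|\cos\theta|+|\cos\theta'|)}{|z|^2|\zeta|^2}.$$
Then (3.4) follows from (3.3) and Young's inequality.

*Comparable scales: $|i-j|\le1$.* Rescale so that $i=0$. The singular part of $\mathcal K$ is $N(z,\zeta)-N(z,\bar\zeta)$, where
$$N(z,\zeta)=\frac{(z-\zeta)^\perp\cdot(\nabla f(z)-\nabla f(\zeta))}{2\pi|z-\zeta|^2}.$$
In particular $\mathcal K$ is bounded. The following three regions cover $A_i\times A_j$. In the first two we estimate $|\mathcal K|$, so overlaps do not matter.

1. *Both $|\cos\theta|$ and $|\cos\theta'|$ are at least $\frac14$.* In this part of $A_i\cup A_j$ we have $y\le Ch$. Splitting at $y=(H_i+H_j)^{1/2}$ shows that the mass of $\omega$ there is at most $C(H_i+H_j)^{1/2}$. This gives the required bound.

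2. *$|\cos\theta|\le\frac14$ and $|\cos\theta'|\ge\frac12$, or the reverse.* Here $\mathcal K$ is smooth in $\theta'$ and vanishes when $\eta=0$. So $|\mathcal K|\le C\eta\le Ch(\zeta)$, which suffices.

3. *Both $|\cos\theta|$ and $|\cos\theta'|$ are at most $\frac12$.* This region is a product set, on which $x^2\le Ch$. Write $d=z-\zeta$ and $\nabla f(z)-\nabla f(\zeta)=Bd$, where $B=\int_0^1D^2f(\zeta+sd)\,ds$ is smooth in $(z,\zeta)$. Then
$$2\pi N(z,\zeta)=-B_{12}+2B_{12}\frac{d_1^2}{|d|^2}+(B_{22}-B_{11})\frac{d_1d_2}{|d|^2}.$$
The terms of $\mathcal K$ containing an indicator function have a factor $k$, so they are $O(|x|+|\xi|)$. Remove these and the last two terms of $N(z,\zeta)$. What remains is smooth, and by (3.2) it vanishes for $x=\xi=0$. So it is also $O(|x|+|\xi|)$. Since $B=D^2f(z)+O(|d|)$, we obtain
$$\mathcal K=\frac{(f_{yy}-f_{xx})(z)}{2\pi}\,\frac{d_1d_2}{|d|^2}+O\!\left(\frac{d_1^2}{|d|^2}\right)+O(|x|+|\xi|).$$
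Lemma 6 controls the first two terms, and (3.3) controls the third. ∎

## 4. A maximum principle for the strain

Let $p(t)$ be the trajectory starting at the origin. It stays on the axis. We use coordinates centred at $p(t)$, in which the vorticity is transported by the field $V$ of (2.2).

**Proposition 7.** There is an absolute constant $\Lambda_1$ with the following property. Let $0\le\omega_0\le1$ be Lipschitz and compactly supported on $\overline{\mathbb H}$, with $\omega_0\le y$ for $x\ge0$. Suppose that, for some $r_0\le1$ and all $t\ge0$,
$$\Sigma(t,r_0)\ge\Lambda_1,\qquad \omega(t,z)=0\ \text{ for }x\ge r_0/50. \tag{4.1}$$
Then for all $t\ge0$,
$$\Sigma(t,r)\ge\tfrac12\Sigma(t,r_0)\ \text{ for }0<r\le r_0,\qquad\text{and}\qquad\omega(t,z)\le y\ \text{ on }S .$$

*Proof.* Let $\mathcal A_r=\{r<|z|<r_0\}\cap\mathbb H$ and $\Sigma_0=\Sigma(t,r_0)$. Define
$$F(t,r)=\int_{\mathcal A_r}f\omega,\qquad H(t,r)=\int_{\mathcal A_r}h\omega\ge0 .$$
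Then
$$\Sigma(t,r)=\Sigma_0+\tfrac2\pi F(t,r)+\tfrac1\pi H(t,r). \tag{4.2}$$
We choose a large absolute constant $M$, and then $\Lambda_1$ much larger than $M$.

Since $f\ge0$ for $x\le0$ and $\omega_0\le y$ for $x\ge0$, we have $F(0,r)\ge-M$ for all $r$. Assume that on a time interval $[0,T]$,
$$\inf_rF(t,r)\ge-2M,\qquad\sup_S\,\omega(t)/y\le2. \tag{4.3}$$

Both quantities are continuous in $t$. For the first, this holds because $\omega$ is Lipschitz and vanishes at the origin. For the second, note that $\omega$ is Lipschitz and vanishes on the positive $x$-axis. Over a short time, the flow moves a point by $o(1)|z|$ and changes its height by a factor $1+o(1)$, uniformly in $z$. It therefore suffices to improve the constants in (4.3) to $-M$ and $1$.

By (4.2) and (4.3),
$$\tfrac12\Sigma_0\le\Sigma(t,r)\le\Sigma_0+\log(r_0/r)\qquad(0<r\le r_0). \tag{4.4}$$

*The bound on $S$.* By (4.1), points of $\overline S$ with positive vorticity satisfy $|z|<r_0$. On the ray $\cos\theta=1/20$, (2.3) and (4.4) give
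$$\frac d{dt}\cos\theta=-2\Sigma\cos\theta\sin^2\theta+O(1)<0 .$$
So a particle with positive vorticity that lies in $S$ at time $t$ has been in $S$ since time $0$. By Lemma 4 it satisfies $\dot y\ge(\Sigma-C)y\ge0$. Its vorticity is therefore at most $y(0)\le y(t)$.

*The bound on $F$.* Fix $r$ and suppose that $F(t,r)\le-M$. The flux of $f\omega$ through the two semicircles bounding $\mathcal A_r$ is at most $C(\Sigma(r)+\Sigma_0+1)\le C\Sigma(r)$ in absolute value. Hence
$$\partial_tF(t,r)\ge\int_{\mathcal A_r}\Sigma(|z|)\,\omega\,Lf+\int_{\mathcal A_r}\omega\,\nabla f\cdot E-C\Sigma(r).$$

In the second integral split $E=E[\omega\mathbf 1_{\mathcal A_r}]+E[\omega\mathbf 1_{\mathcal A_r^c}]$. By Proposition 5 and (2.3), its absolute value is at most
$$CH(r)+C\int_{\mathcal A_r}|z|^{-3}\left(r+\frac{|z|^2}{r_0}\right)\le CH(r)+C .$$

In the first integral use (3.1). By (4.3) and (4.4), we have $\int_{S\cap\mathcal A_r}\Sigma(|z|)|z|^{-2}\omega\le C\Sigma_0$. We obtain
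$$\partial_tF(t,r)\ge-4\int_{\mathcal A_r}\Sigma(|z|)f\omega+\left(\tfrac14\Sigma_0-C\right)H(r)-C\Sigma(r).$$
Integrate by parts in the radial variable, using (4.2):
$$-4\int_{\mathcal A_r}\Sigma(|z|)f\omega=-4\Sigma(r)F(r)+\frac4\pi F(r)^2+\frac4\pi\int_{\mathcal A_r}F(|z|)\,h\omega\ \ge\ 4M\Sigma(r)-3MH(r).$$
Consequently
$$\partial_tF(t,r)\ge(4M-C)\,\Sigma(r)+\left(\tfrac14\Lambda_1-3M-C\right)H(r)>0 ,$$
since $C$ does not depend on $M$ or $\Lambda_1$. So $F(\cdot,r)$ cannot fall below $-M$.

Thus (4.3), and with it (4.4), holds for all time. ∎

## 5. Sadovskii patches

It remains to arrange the large-scale hypothesis (4.1). Sadovskii patches were constructed in [CJS] and [HT], and the variational problem below and its stability were studied in [ACJSW]. We prove everything that we use.

Write $u=(\psi_y,-\psi_x)$, where
$$\psi(z)=\int G(z,\zeta)\,\omega(\zeta)\,d\zeta,\qquad G=\frac1{2\pi}\log\frac{|z-\bar\zeta|}{|z-\zeta|}.$$
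Let $\phi=\psi/y$. This is the average of $u_1$ over the vertical segment below $z$, and $\phi=u_1$ on the axis.

The kernel in (2.1) is bounded by each of $|z-\zeta|^{-1}$, $\eta|z-\zeta|^{-2}$ and $\eta(y|z-\zeta|)^{-1}$. Splitting the integral at an optimal distance from $z$ gives, for $|\omega|\le1$,
$$\|u\|_\infty\le C\|\omega\|^{1/3},\qquad|u(z)|+|\phi(z)|\le C(\|\omega\|/y)^{1/2}. \tag{5.1}$$
The same kernel bounds show that $\phi\to0$ at infinity. They also show that weak-$*$ convergence of vorticities with bounded $\|\omega\|$ implies locally uniform convergence of velocities.

Let $\mathcal E(\omega)=\frac12\int\psi\omega$. By (5.1), there is a smallest constant $E_*$ such that $\mathcal E(\omega)\le E_*\|\omega\|^{4/3}$ whenever $0\le\omega\le1$. This inequality is invariant under dilations. A *Sadovskii patch* is an extremizer with $\|\omega\|=1$. Put $W=\frac43E_*$.

**Lemma 8.** Suppose $0\le\omega_n\le1$, $\|\omega_n\|\to1$ and $\mathcal E(\omega_n)\to E_*$. Then a subsequence converges in $\|\cdot\|$, after horizontal translations, to a Sadovskii patch. Every Sadovskii patch has the form $Q=\mathbf 1_{\{\phi>W\}}$.

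*Proof.* We have $\sup\phi_n\ge2\mathcal E(\omega_n)/\|\omega_n\|$. By (5.1), $|u_n|$ is therefore bounded below at some point of bounded height. After translating and passing to a subsequence, $\omega_n\rightharpoonup Q$ weakly-$*$, with $m=\|Q\|\in(0,1]$.

Split $\omega_n$ at $|z|=R$. The energy of the inner part tends to $\mathcal E(Q\mathbf 1_{|z|<R})$. The interaction of the two parts is at most $\sup_{|z|\ge R}\phi_Q+o(1)$. Letting $n\to\infty$ and then $R\to\infty$ gives
$$E_*\le\mathcal E(Q)+E_*(1-m)^{4/3}\le E_*\left(m^{4/3}+(1-m)^{4/3}\right).$$
Hence $m=1$ and $Q$ is an extremizer.

For any extremizer, the first variation gives $\int(\psi-Wy)(\omega-Q)\le0$ for all $0\le\omega\le1$ with $\|\omega\|<\infty$. So $Q=1$ where $\phi>W$, and $Q=0$ where $\phi<W$. Almost everywhere on $\{\psi=Wy\}$ we have $Q=-\Delta\psi=0$. Thus $Q=\mathbf 1_{\{\phi>W\}}$. Finally, since $Q$ is an indicator function,
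$$\|\omega_n-Q\|=\|\omega_n\|+\|Q\|-2\int yQ\omega_n\to0. \tag{5.2}$$
This proves the lemma. ∎

In particular $Q$ has compact support, and $Q(x-Wt,y)$ solves the Euler equation.

**Lemma 9.** After a horizontal translation, a Sadovskii patch $Q$ has the following properties.

(i) For some $l_Q>0$, the function $U_Q(x)=u_1(x,0)-W$ is positive on $(-l_Q,0)$ and negative outside $[-l_Q,0]$.

(ii) $u_1(x,y)\le u_1(x,0)$ everywhere, and $Q=0$ for $x\ge0$.

(iii) $\Sigma_Q(r)$ increases to $+\infty$ as $r\downarrow0$.

*Proof.* We use the Riesz rearrangement inequality and its equality case [LL, Theorems 3.7 and 3.9]. If $J$ is strictly symmetric decreasing and $g_1,g_2\geq0$, then $\iint g_1(a)J(a-b)g_2(b)$ does not decrease under symmetric decreasing rearrangement of $g_1$ and $g_2$. If equality holds with a finite nonzero value, then $g_1$ and $g_2$ are a common translate of their rearrangements.

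Apply this in the variable $x$, for fixed $y$ and $\eta$. It shows that the horizontal sections of $Q$ are intervals with a common centre. Hence $u_1(x,0)$ is symmetric about that centre and strictly decreasing away from it.

Next define $\mu(x,Y)=Q(x,|Y|)/|Y|$ for $Y\in\mathbb R^3$. The identity
$$\frac{G(z,\zeta)}{y\eta}=\frac1{2\pi}\int_{-1}^1\frac{ds}{(x-\xi)^2+y^2+\eta^2-2y\eta s}$$
shows that on $\mathbb R^4$,
$$\phi(x,|Y|)=\frac1{4\pi^2|\cdot|^2}*\mu,\qquad \|Q\|=\frac1{4\pi}\int\mu,\qquad\mathcal E(Q)=\frac1{8\pi}\int\phi\mu .$$
Rearrangement in $Y$ preserves the constraint $0\le\mu\le1/|Y|$. So the radial function $\mu(x,\cdot)$ is symmetric decreasing for almost every $x$. It follows that $\phi$ is nonincreasing in $y$, and therefore
$$u_1=\partial_y(y\phi)\le\phi\le u_1(x,0).$$
Since $\phi>W$ somewhere and $\phi\to0$ at infinity, (i) and (ii) follow.

By (ii), $kQ\ge0$, so $\Sigma_Q$ is monotone. Suppose that it has a finite limit $\Sigma_*>0$. Then $Q(r\,\cdot)\to0$ locally in measure as $r\to0$. By scaling and the bounds on $e$, this gives $E(z)=o(|z|)$. Since $u(0)=(W,0)$, (2.2) yields
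$$\psi-Wy=-\Sigma_*xy+o(|z|^2).$$
Hence $Q=1$ near the origin in a sector around $\theta=3\pi/4$. This contradicts $\int kQ<\infty$. ∎

Let $\mathcal M$ be the set of Sadovskii patches normalized as in Lemma 9. Uniqueness will not be needed. By (5.1) and (i), the two zeros of $u_1(\cdot,0)-W$ depend continuously on the patch. By Lemma 8, $\mathcal M$ is therefore compact. Put
$$D(\omega)=\min_{Q\in\mathcal M}\|\omega-Q\| .$$

The next lemma is orbital stability, with the shift given by the fluid particle $p(t)$.

**Lemma 10.** For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $0\le\omega_0\le1$ is Lipschitz and compactly supported, and $D(\omega_0)\le\delta$, then $D(\omega(t,p(t)+\cdot))<\varepsilon$ for all $t\ge0$.

*Proof.* We first record a standard compactness fact. Suppose such data converge in $\|\cdot\|$ to a Sadovskii patch. Their velocities are uniformly bounded and log-Lipschitz. By the Arzelà–Ascoli theorem and Yudovich's uniqueness theorem, their flows converge to the flow of the travelling wave, locally uniformly in space and in $t\in\mathbb R$. The vorticities converge weakly-$*$, and hence in $\|\cdot\|$ by (5.2), locally uniformly in time.

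Write $Q^q=Q(\cdot+(q,0))$. By compactness of $\mathcal M$, we have $D(Q^q)\to2$ as $|q|\to\infty$, and we may assume that
$$\varepsilon<\min\Big\{1,\ \min_{Q\in\mathcal M}D(Q^{-l_Q})\Big\}.$$

Suppose the lemma fails for a sequence with $D(\omega_{0,n})\to0$. Let $\tilde\omega_n(t)=\omega_n(t,p_n(t)+\cdot)$, and let $t_n$ be the first time at which $D(\tilde\omega_n)=\varepsilon$. The front point of the travelling wave is a trajectory. So the compactness fact forces $t_n\to\infty$.

By conservation of energy and impulse, Lemma 8 applies to $\tilde\omega_n(t_n)$. The translations in that lemma are bounded, because $\varepsilon<1$. Along a subsequence, $\tilde\omega_n(t_n)\to Q^{q_0}$ with $Q\in\mathcal M$ and $q_0\ne0$.

For $s\le0$, the compactness fact now gives $\tilde\omega_n(t_n+s)\to Q^{q(s)}$, where $\dot q=U_Q(q)$ and $q(0)=q_0$. Hence $D(Q^{q(s)})\le\varepsilon$ for all $s\le0$. But by Lemma 9(i), $q(s)$ tends to $+\infty$ or to $-l_Q$ as $s\to-\infty$. Both cases contradict the choice of $\varepsilon$. ∎

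**Proof of Theorem 2.** Let $\Lambda\ge\Lambda_0\ge\Lambda_1$. For fixed $r$, $\Sigma(r)$ is a continuous function of $\omega$ in the norm $\|\cdot\|$. By Lemma 9(iii) and compactness, there is $r_0\le1$ such that $\Sigma_Q(r_0)\ge2\Lambda+1$ for all $Q\in\mathcal M$.

By Lemma 9(i) and (ii), the velocity of any $Q\in\mathcal M$ satisfies, on the whole line $x=r_0/50$,
$$u_1(z)-u_1(0)\le\max_{Q\in\mathcal M}U_Q(r_0/50)<0 .$$
By (5.1), there is therefore $\varepsilon>0$ such that $D(\omega)<\varepsilon$ implies both $\Sigma(r_0)\ge2\Lambda$ and $V_1<0$ on this line.

Take $\delta$ from Lemma 10. For admissible data no particle crosses the line from left to right, so (4.1) holds for all time. Proposition 7 and (2.3) finish the proof. ∎

## 6. Proof of Theorem 1

We keep coordinates centred at $p(t)$, and write $\Phi_t$ for the flow. Constants $c>0$ may now depend on the data.

Fix $\Lambda$ large in terms of $A$ and $\alpha$. Choose $g\in C_c^\infty(\{x<0,\ y>0\})$ with $0\le g\le1$ and $\|g-Q\|<\delta/2$, and extend it oddly in $y$. For small $\rho$, let $0\le\chi\le1$ be a smooth radial cutoff that equals $1$ on $B_{2\rho}$ and is supported in $B_{3\rho}$. Set $\omega_0=g+\chi m$, where
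$$\text{(a) }m=x^2y,\qquad\text{(b) }m=y\,|z-(\rho,0)|^\alpha,\qquad\text{(c) }m=y\,|z|^\alpha .$$
For small $\rho$ these data are admissible and have the stated regularity. They are odd in $y$, so they have finite energy.

By Theorem 2, while $|z|\le r_0$,
$$\text{the sector }\{|x|\le y\}\text{ is forward invariant, and }\dot y\ge\tfrac\Lambda2y\text{ in it}. \tag{6.1}$$

We also use the identity $\nabla^\perp\omega(t,\Phi_t)=D\Phi_t\nabla^\perp\omega_0$. It shows that $\int ds/|\nabla\omega|$ along a transported regular level arc is conserved.

In cases (b) and (c), let $(x_*,0)$ be the singular point. Near it we have $\partial_y\omega_0\ge|z-(x_*,0)|^\alpha$, so the level curves in $\mathbb H$ are graphs over $x$. On an arc lying over a subinterval of $[x_*,x_*+b]$, the conserved integral is $\int dx/\partial_y\omega_0\le b^{1-\alpha}/(1-\alpha)$. If $z_1(t)$ and $z_2(t)$ are the trajectories of its endpoints, then
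$$\|\nabla\omega(t)\|_\infty\ge c\,b^{\alpha-1}\,|z_1(t)-z_2(t)|. \tag{6.2}$$

### The Hessian bound in (a)

By (6.1), the first time at which the particle starting from $(0,\ell)$ reaches height $\rho$ is a continuous function of $\ell\in(0,\rho]$. It is $0$ for $\ell=\rho$ and tends to infinity as $\ell\to0$. Given $t$, choose $\ell$ so that this time equals $t$. Then $\ell\le\rho e^{-\Lambda t/2}$.

At the points $(0,y)$ with $y\le\rho$ we have $\nabla\omega_0=0$ and $D^2\omega_0=\operatorname{diag}(2y,0)$. Since $\det D\Phi_t=1$, it follows that
$$|D^2\omega(t,\Phi_t(0,y))|=2y\,|\partial_y\Phi_t(0,y)|^2 .$$
Therefore
$$\rho\le\int_0^\ell|\partial_y\Phi_t(0,y)|\,dy\le\sqrt{2\ell\,\|\nabla^2\omega(t)\|_\infty}\,.$$
This gives $\|\nabla^2\omega(t)\|_\infty\ge\frac\rho2e^{\Lambda t/2}$.

### Part (b)

Consider a particle with positive vorticity in the sector $\{0<y\le2x\}$. By (4.1), it lies in $B_{r_0}$. Proposition 7 and Lemma 4 give $\dot x/x=-\Sigma+O(1)$ and $\dot y/y=\Sigma+O(1)$. Thus, with an absolute constant $C_1$,
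$$\frac d{dt}\log\frac yx\ge\Lambda,\qquad\left|\frac d{dt}\log(xy)\right|\le C_1. \tag{6.3}$$
In particular, such a particle has been in this sector since time $0$.

Given a large $t$, choose $\ell$, by continuity as above, so that the particle $z_1$ starting from $(\rho,\ell)$ first meets the diagonal at time $t$. Write $z_1(t)=(a,a)$. By (6.3),
$$\ell\le\rho e^{-\Lambda t},\qquad a^2\ge\rho\ell e^{-C_1t}.$$

Let $K=(2C_1+1)/\alpha$, assume $\Lambda>K$, and put $b=\ell e^{Kt}\le\rho$. Let $z_2(0)$ be the point on the same level curve as $z_1(0)$, to its right, at distance $b$ from $(\rho,0)$. Its height is $\ell e^{-\alpha Kt}$. So the product of its coordinates is at most $2\rho\ell e^{-(2C_1+1)t}$.

Suppose that $|z_2(t)-z_1(t)|\le a/4$. Then $z_2(t)$ lies in the sector above, and the product of its coordinates is at least $a^2/2$. By (6.3), this product was initially at least $\frac12\rho\ell e^{-2C_1t}$. For large $t$ this is a contradiction.

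Hence $|z_2(t)-z_1(t)|>a/4$, and (6.2) gives
$$\|\nabla\omega(t)\|_\infty\ge c\,a\,b^{\alpha-1}\ge c\,\ell^{\alpha-1/2}e^{-(C_1+K)t}\ge c\,e^{[(1/2-\alpha)\Lambda-C_1-K]\,t}.$$
This proves (b) for large $\Lambda$. Bounded times are covered by decreasing $c$.

### Part (c) and the Hölder bounds in (a)

Fix $t$. Let $M$ be the larger of $K'(1+t)$ and the supremum to be estimated, where $K'$ is a large constant depending on the data.

The Schauder estimate gives $[\nabla u(s)]_{C^{1/2}}\le CM$ for $s\le t$. By oddness and Theorem 2, $\nabla V(s,0)=\operatorname{diag}(-\sigma,\sigma)$ with $\sigma(s)\ge\Lambda/2$. On the ball of radius $r=M^{-4}$ we therefore have
$$\nabla V=\operatorname{diag}(-\sigma,\sigma)+O(1/M),\qquad V_2=(\sigma+O(1/M))\,y. \tag{6.4}$$
Put $\Gamma=\exp\int_0^t\sigma\ge e^{\Lambda t/2}$ and $\ell=r/(4\Gamma)$. By (6.1) and (6.4), a particle starting in $\{|x|\le y\le\ell\}$ stays in $B_{r/2}$ up to time $t$. Its height is multiplied by $\Gamma(1+O(1/K'))$. Let $z_1$ be the trajectory starting from $(0,\ell)$.

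*Case (c).* The point $(\ell',\ell')$ with $\ell'=2^{-\alpha/(2+2\alpha)}\ell$ lies on the same level curve as $(0,\ell)$. At time $t$ the heights of the two particles differ by at least $cr$. By (6.2),
$$M\ge cr\ell^{\alpha-1}\ge cM^{-4}\Gamma^{1-\alpha},\qquad\text{so}\qquad M\ge ce^{(1-\alpha)\Lambda t/10}.$$

*Case (a).* Let $z_2$ be the trajectory with $z_2(t)=z_1(t)+(\ell,0)$, and put $d=z_2-z_1$. Going backward in time, (6.4) preserves the inequality $|d_2|\le d_1$ and gives
$$d_1(s)=\ell\,e^{\int_s^t\sigma}\,(1+O(1/K')).$$
In particular $z_2$ remains in $B_r$, and $z_2(0)$ has coordinates comparable to $r$ and $\ell$. Its vorticity is thus at least $cr^2\ell$.

Both $\omega(t)$ and $\nabla\omega(t)$ vanish at $z_1(t)$, so this vorticity is also at most $M\ell^{1+\beta}$. Hence $M\ge cM^{-8}\Gamma^\beta$, that is, $M\ge ce^{\beta\Lambda t/18}$.

In both cases $M>K'(1+t)$ for large $t$, so $M$ equals the supremum in question. Taking $\Lambda$ large finishes the proof. ∎

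## 7. Proof of Theorem 3

With Theorem 2 in hand, the trapezoid argument of [KS] applies. Let $C_2$ be a large absolute constant, and take $\Lambda_0>C_2$. Define $a(t)$ and $b(t)$ by
$$\dot a=-(\Sigma(t,a)-C_2)\,a,\qquad\dot b=-(\Sigma(t,b)+C_2)\,b,\qquad a(0)=a_0,\quad b(0)=b_0 .$$
Both functions are positive and decreasing.

On the sides $x=-a$ and $x=-b$ of the trapezoid $T(a,b)$, (2.3) gives $\frac d{dt}|x|=-(\Sigma(t,|x|)+O(1))|x|$. On the diagonal side, $y/|x|$ increases, because $\Sigma\ge\Lambda_0$. So no particle enters the moving trapezoid. Hence $\omega(t)\ge\frac12$ on $T(a(t),b(t))$ as long as $a<b$.

Put $R=\log(b/a)$, and consider the contributions to $\Sigma(t,a)-\Sigma(t,b)$.

* The trapezoid contributes at least $\frac1{4\pi}R-C$.
* The rest of $\{x<0\}$ contributes a nonnegative amount.
* The sector $0\le\cos\theta\le\frac1{20}$ contributes at least $-\frac1{400\pi}R$.
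* The sector $S$, where $\omega\le y$, contributes at least $-C$.

Since $\frac{99}{400\pi}>\frac1{13}$, we obtain $\dot R\ge R/13-C_3$ with $C_3$ absolute. If $\log R_0\ge13C_3+1$, then $R(t)\ge e^{t/13}$ for all $t$. In particular, $a<b$ persists.

Finally, $\omega(t,0)=0$ and $\omega(t,(-a,0))\ge\frac12$. Since $b\le\frac12$,
$$\|\nabla\omega(t)\|_{L^\infty(\mathbb H)}\ge\frac1{2a}=\frac{e^R}{2b}\ge\exp(e^{t/13}).$$
This proves Theorem 3. ∎
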